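\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\by}{\mathbf y}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
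\DeclareMathOperator{\diag}{diag}

\title{Eigenvector universality for addition of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the eigenvectors of $A+UBU^*$, where $A$ and $B$ are deterministic Hermitian $N\times N$ matrices with regular limiting densities and $U$ is Haar unitary. We prove the eigenstate thermalization hypothesis with the optimal error $N^{-1/2+\eps}$ for all pairs of eigenvectors, including those at the spectral edges. We then show that each eigenvector is close in total variation to an explicit function of a Gaussian vector. This yields Gaussian coordinates, a Gumbel law for the largest normalized coordinate, and a central limit theorem for the expectation of any bounded observable. The proofs rest on a special linear combination of two integration by parts identities whose cross-terms are unusually small. Bao, Erd\H{o}s and Schnelli introduced this device to prove eigenvalue rigidity at the edge.
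\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Voiculescu \cite{Voi}, the eigenvalue distribution of $H=A+UBU^*$, with $U$ Haar unitary, is approximated by the free additive convolution of the eigenvalue distributions of $A$ and $B$. The local behavior of the eigenvalues is now well understood. After the work of Kargin \cite{Kar}, optimal local laws were obtained by Bao, Erd\H{o}s and Schnelli, first in the bulk \cite{BES15,BES15b,BES16} and then at the regular edges \cite{BES17}. Bulk universality is due to Che and Landon \cite{CL} and the Tracy--Widom law to Ji and Park \cite{JP}; see also Ahn \cite{Ahn}.

Much less is known about the eigenvectors $u_1,\dots,u_N$. Subordination \cite{Bia} suggests that an eigenvector at energy $E$ has a Lorentzian variance profile $\Gamma_E(A)$; this prediction underlies the denoising method of \cite{BABP}. The local laws show that bulk eigenvectors are delocalized, and they confirm the profile after averaging over $N^{\eps}$ consecutive eigenvectors. For an \emph{individual} eigenvector there are two classical predictions. The \emph{eigenstate thermalization hypothesis} \cite{Deu,Sre} asserts that $u_i^*Du_j$ is within about $N^{-1/2}$ of a deterministic multiple of $\delta_{ij}$, for every bounded $D$. Berry's \emph{random wave conjecture} \cite{Ber} asserts that $u_i$ behaves like a Gaussian vector.

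For Wigner matrices, Gaussianity of finitely many coordinates was proved by Bourgade and Yau \cite{BY}. Thermalization at the optimal rate is due to Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES21}, and Gaussian fluctuations of $u_i^*Du_i$ were obtained in \cite{CES22,BL}. There are extensions to deformed Wigner matrices \cite{Ben,CEHK}, and thermalization has been studied for Wigner-type matrices \cite{ER}, at singularities of the density \cite{CEH,EHR} and for sample covariance matrices \cite{SC}. These ensembles are built from independent or weakly dependent random variables. To our knowledge, both predictions have remained open for $A+UBU^*$, even in the bulk.

In this paper we prove both, throughout the spectrum, under the assumptions of \cite{BES17}. Our form of the random wave conjecture is stronger than those just mentioned: it describes all $N$ coordinates of $u_i$ at once, in total variation. At this precision $u_i$ is \emph{not}, in general, a normalized Gaussian vector. The two quantities $u_i^*Au_i$ and $u_i^*A^2u_i$ have a different covariance, which we compute, and this is the only correction.

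The results are stated in Section~\ref{s.results}. Section~\ref{s.profile} contains the deterministic analysis and Section~\ref{s.structure} explains the plan of the proof. We indicate the main point here. In a high moment estimate by integration by parts, the precision is limited by the \emph{cross-term}, in which the derivative falls on another copy of the quantity being estimated. The key idea of \cite{BES17} is to combine two fluctuating quantities with special weights so that their cross-terms cancel to leading order. We apply this idea to products of two Green functions. Let $a$ and $q$ be the linear and the quadratic polynomial in $A$ given by the standardized mean and variance of the profile. Then
\[
[\mathcal X+a\mathcal Xa,\,a]=a\mathcal Xq-q\mathcal Xa
\]
for every matrix $\mathcal X$. Hence rotating $U$ in the direction $\mathcal X+a\mathcal Xa$ perturbs $H$, up to conjugation, by a matrix with a centered observable on \emph{both} sides, while each summand alone produces only one. The extra factor makes the thermalization estimate self-improving. The same combination later shows that conditioning on one eigenvector hardly affects the others.

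Several other ingredients are borrowed. Recursive moment estimates go back to \cite{LS}. The control of overlaps through $\tr(\Im G\,D\,\Im G\,D^*)$ and the reduction of long products to this quantity come from \cite{CES21}, and energy-dependent centering is used in \cite{CEHK}. Lemma~\ref{l.KR} is a Kac--Rice formula of the type used for Gaussian matrices in \cite{EKS,Fyo}.

\smallskip
\emph{Notation:} We write $\tr=N^{-1}\Tr$, $\|X\|_2=(\tr X^*X)^{1/2}$, and $\|X\|$ for the operator norm. Positive constants $c,C$ do not depend on $N$, and $x\sim y$ means $cy\le x\le Cy$. An event has \emph{overwhelming probability} if its complement has probability $O(N^{-k})$ for every $k$. We write $X\prec Y$ or $X=O_\prec(Y)$ if, for every $\eps>0$, $|X|\le N^\eps Y$ with overwhelming probability, uniformly in all deterministic parameters.

\section{The model and the main results}\label{s.results}

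\subsection{Model and assumptions}
Let $A$ and $B$ be real diagonal $N\times N$ matrices with empirical eigenvalue distributions $\mu_A$ and $\mu_B$. Let $U$ be Haar distributed on the unitary group, and set
\[
H=A+\wt B,\qquad \wt B=UBU^*,\qquad G(z)=(H-z)^{-1}.
\]
The eigenvalues $\lambda_1\le\dots\le\lambda_N$ have orthonormal eigenvectors $u_1,\dots,u_N$, whose phases we choose uniformly and independently. We put $v_i=U^*u_i$.

\begin{assumption}\label{a.main}
There are $N$-independent probability measures $\mu_\alpha$ and $\mu_\beta$ such that:
\begin{itemize}
\item[(i)] Each has a density that is supported on one compact interval and is continuous and positive in its interior. Near each endpoint the density is comparable to a power of the distance to that endpoint, with exponent in $(-1,1)$.
\item[(ii)] At least one of them has a bounded Stieltjes transform.
\item[(iii)] For every $\eps>0$ and large $N$, the L\'evy distances satisfy $d_L(\mu_A,\mu_\alpha)+d_L(\mu_B,\mu_\beta)\le N^{-1+\eps}$, and the spectra of $A$ and $B$ lie within $\eps$ of the supports of $\mu_\alpha$ and $\mu_\beta$, respectively.
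\end{itemize}
\end{assumption}

This assumption is in force throughout. The measure $\mu_\alpha\boxplus\mu_\beta$ is then supported on a single interval $\mathcal I=[E_-,E_+]$, see \cite{BES18}. Let $\gamma_i$ be its $i/N$-quantile, $m$ its Stieltjes transform, and $F=-1/m$. The subordination functions $\omega$ and $\wt\omega$ satisfy
\begin{equation}\label{e.sub}
m(z)=\int\frac{\dd\mu_\alpha(x)}{x-\omega(z)}=\int\frac{\dd\mu_\beta(x)}{x-\wt\omega(z)},\qquad \omega(z)+\wt\omega(z)-z=F(z),
\end{equation}
and extend continuously to $\R$. For $E\in\mathcal I$, with $m,F,\omega$ evaluated at $E$, we define
\begin{equation}\label{e.defs}
\begin{gathered}
t=|m|^2\Big(\int\frac{\dd\mu_\alpha(x)}{|x-\omega|^2}\Big)^{-1},\qquad \Gamma_E(x)=\frac{t|F|^2}{|x-\omega|^2},\qquad x_E=\omega-tF,\qquad \sigma=\sqrt{t(1-t)}\,|F|,\\
a(x)=\frac{x-x_E}{\sigma},\qquad q=a^2-1,\qquad \ell=(\ell_1,\ell_2)^T=(2\sigma\Re m,\,1-t)^T .
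\end{gathered}
\end{equation}
We will see that $\Gamma_E\,\dd\mu_\alpha$ is a probability measure with mean $x_E$ and variance $\sigma^2$. We often drop the index $E$, and we also write $\Gamma,a,q$ for the matrices $\Gamma_E(A),a(A),q(A)$. A tilde marks the analogous objects built from $\mu_\beta$, $\wt\omega$ and $\wt B$.

Let $\Sigma$ be the Gram matrix of $(a,q)$ and $\mathbf M$ the Gram matrix of $(1,a,q)$ in $L^2(\Gamma^2\dd\mu_\alpha)$. With $J=\diag(-1,1)$, set
\begin{equation}\label{e.P}
\mathbf P_E=\Sigma^{-1}+\ell\ell^T+J\big(\wt\Sigma^{-1}+\wt\ell\,\wt\ell^{\,T}\big)J-\diag(2,1).
\end{equation}
This matrix is positive definite by Proposition~\ref{p.det} below.

\subsection{Main results}

\begin{thm}[Eigenstate thermalization]\label{t.eth}
Uniformly in deterministic matrices $D$ with $\|D\|\le1$,
\begin{equation}\label{e.eth}
\max_{1\le i,j\le N}\big|u_i^*Du_j-\delta_{ij}\tr\big(\Gamma_{\gamma_i}(A)D\big)\big|\prec N^{-1/2}.
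\end{equation}
The same holds for $v_i^*Dv_j$, with $\wt\Gamma_{\gamma_i}(B)$ in place of $\Gamma_{\gamma_i}(A)$.
\end{thm}

\begin{thm}[Law of an eigenvector]\label{t.tv}
Let $N$ be large, let $1\le i\le N$, and evaluate \eqref{e.defs} and \eqref{e.P} at $E=\gamma_i$. One can couple $(\lambda_i,u_i)$ with a standard complex Gaussian vector $\xi\in\C^N$ and a centered Gaussian vector $\by\in\R^2$ of covariance $(N\mathbf P)^{-1}$, so that $\lambda_i,\xi,\by$ are independent and
\begin{equation}\label{e.tv}
u_i=\big(Np(A)\big)^{-1/2}\xi
\end{equation}
with probability at least $1-N^{-1/9}$. Here $p=p_{\xi,\by}$ is the real polynomial of degree at most two, with $p(A)>0$, for which the right side $u$ of \eqref{e.tv} satisfies
\begin{equation}\label{e.constraint}
(u^*u,\;u^*au,\;u^*qu)=(1,\by).
\end{equation}
With overwhelming probability $p$ exists and is unique, and $\|p(A)-\Gamma^{-1}\|\prec N^{-1/2}$.
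\end{thm}

\begin{cor}\label{c.main}
Let $i=i(N)$ be any sequence of indices, and $E=\gamma_i$.
\begin{itemize}
\item[(i)] For deterministic unit vectors $x$, the variable $\sqrt N\,x^*u_i/\sqrt{x^*\Gamma x}$ converges in law to a standard complex Gaussian.
\item[(ii)] For $s\in\R$, $\;\P\big(\max_k N|u_i(k)|^2/\Gamma_{kk}\le\log N+s\big)\to\exp(-\mathrm e^{-s})$.
\item[(iii)] Let $D$ be deterministic and Hermitian with $\|D\|\le1$. Define $(\pi_0,\pi_1,\pi_2)^T=\mathbf M^{-1}(\tr\Gamma^2bD)_{b=1,a,q}$, $\pi=(\pi_1,\pi_2)^T$ and $D^\perp=D-\pi_0-\pi_1a-\pi_2q$. If
$\pi^T\mathbf P^{-1}\pi+\tr(\Gamma D^\perp\Gamma D^\perp)\to V$,
then $\sqrt N\,(u_i^*Du_i-\tr\Gamma D)$ converges in law to $\mathcal N(0,V)$.
\end{itemize}
\end{cor}

\begin{rem}
Part (iii) shows that the power $N^{-1/2}$ in \eqref{e.eth} is optimal. It also shows that the correction $p-\Gamma^{-1}$ matters. Let $\mu_\alpha=\mu_\beta$ be semicircular of variance $1/2$, and let $E=0$ and $D=A$. Then $\sigma^2=1/4$, $\Sigma_{11}=2/3$, $\mathbf P_{11}=1$ and $\mathbf P_{12}=0$, so $V=1/4$. The normalized Gaussian vector $\Gamma^{1/2}\xi/\|\Gamma^{1/2}\xi\|$ would give $\sigma^2\Sigma_{11}=1/6$.
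\end{rem}

\begin{rem}
We have not optimized the exponent $1/9$. We do not treat Haar orthogonal $U$, or the joint law of several eigenvectors.
\end{rem}

\section{Properties of the eigenvector profile}\label{s.profile}

We first list the known results that we use. Let $\kappa_E$ be the distance from $E$ to $\{E_-,E_+\}$, and let $\hat\imath=\min(i,N+1-i)$.

\begin{thm}[Bao, Erd\H{o}s and Schnelli]\label{t.known}\leavevmode
\begin{itemize}
\item[(a)] For $E\in\mathcal I$, we have $|m(E)|\sim1$ and $\Im m(E)\sim\Im\omega(E)\sim\sqrt{\kappa_E}$, and $\omega(E)$ has distance at least $c$ from the support of $\mu_\alpha$. The function $\omega$ extends analytically across $(E_-,E_+)$. Near $E_\pm$ it is a convergent power series in $\sqrt{\pm(z-E_\pm)}$ with real coefficients.
\item[(b)] For fixed $\eps>0$, bounded deterministic diagonal $D$, and $z=E+\ii\eta$ with $E\in\mathcal I$ and $N^{-1+\eps}\le\eta\le1$,
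\[
\tr D\big(G(z)-(A-\omega(z))^{-1}\big)\prec(N\eta)^{-1}.
\]
\item[(c)] For all $i$, we have $|\lambda_i-\gamma_i|\prec N^{-2/3}\hat\imath^{-1/3}$.
\end{itemize}
The same statements hold with the roles of $A$ and $B$ exchanged.
\end{thm}

For (a), see \cite[Lemmas 3.7 and 3.8, and their proofs]{BES17} and \cite{BES18,Bel}. Part (b) is \cite[Theorem~2.5]{BES17} at the edges and \cite[Theorem~2.4]{BES16} in the bulk. There it is stated with the $N$-dependent subordination function, which is compared with $\omega$ in \cite[Lemma~3.12]{BES17} and \cite{BES15}. Part (c) is \cite[Corollary~2.8]{BES17}.

In particular, $\omega$ and $m$ are $\frac12$-H\"older continuous near $\mathcal I$. By Assumption~\ref{a.main}(iii), we also have $\tr f(A)=\int f\,\dd\mu_\alpha+O_\prec(N^{-1})$ if $f$ is smooth near the support of $\mu_\alpha$.

Write $\la f\ra=\int f\,\Gamma\,\dd\mu_\alpha$. Given $E_1,E_2\in\mathcal I$, we evaluate \eqref{e.defs} and $\la\cdot\ra$ at $E_1$, and set
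\begin{equation}\label{e.S}
\begin{gathered}
\zeta=a(\omega(E_2)),\qquad h=\frac1{a-\zeta},\qquad n_1=\la ah\ra,\qquad n_2=\la qh\ra,\qquad\Delta=\frac{E_2-E_1}{\sigma},\\
\mathcal S(E_1,E_2)=n_1\wt n_2+n_2\wt n_1-\Delta n_1\wt n_1 .
\end{gathered}
\end{equation}
The function $\mathcal S$ is the stability factor of our problem.

\begin{pro}\label{p.det}
The following statements hold uniformly in $E,E_1,E_2\in\mathcal I$.
\begin{itemize}
\item[(i)] We have $t+\wt t=1$, $\wt\sigma=\sigma\sim1$, $x_E\in\R$ and $x_E+\wt x_E=E$. Moreover,
\begin{equation}\label{e.ids}
\la1\ra=1,\qquad\la a\ra=\la q\ra=0,\qquad\frac1\Gamma=1+\ell_1a+\ell_2q,\qquad\frac1{x-\omega}=\Gamma\Big(m+\frac{\ell_2}\sigma a\Big).
\end{equation}
\item[(ii)] For $x$ near the support of $\mu_\alpha$, we have $\Gamma_E(x)\sim1$, and $E\mapsto\Gamma_E(x)$ is Lipschitz.
\item[(iii)] $|\mathcal S(E_1,E_2)|\sim1$.
\item[(iv)] $c\le\mathbf P_E\le C$.
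\end{itemize}
\end{pro}

\begin{proof}
(i) In the interior of $\mathcal I$, the imaginary parts of \eqref{e.sub} give $\Im\omega=t\,\Im F$, $\Im\wt\omega=\wt t\,\Im F$ and $t+\wt t=1$. Hence $x_E$ is real and $x_E+\wt x_E=E$. These relations extend to $E_\pm$ by continuity, and $t,\wt t\ge c$ by Theorem~\ref{t.known}(a). By definition $\la1\ra=1$. Also $\la x-\bar\omega\ra=t|F|^2m=-t\bar F$ and $\la|x-\omega|^2\ra=t|F|^2$, which identifies the mean and the variance. The last two identities follow by inserting $x-\omega=\sigma a-tF$.

(ii) The profile is a smooth function of $\Re\omega$ and $(\Im\omega)^2$. Both are Lipschitz on $\mathcal I$ by Theorem~\ref{t.known}(a).

(iii) By continuity it suffices to show that $\mathcal S\ne0$. With $n_0=\la h\ra$, we have $n_1=1+\zeta n_0$ and $n_2=\zeta n_1-n_0$.

Suppose first that $E_2$ is an interior point, so that $\Im\zeta>0$. The functions $1$ and $a$ are orthonormal for $\la\cdot\ra$, and $h$ is not in their span. Bessel's inequality gives
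\[
\Im(n_2\bar n_1)=\Im\zeta\,\big(|n_0|^2+|n_1|^2-\la|h|^2\ra\big)<0 .
\]
The same holds with tildes. Thus $\mathcal S=n_1\wt n_1(n_2/n_1+\wt n_2/\wt n_1-\Delta)\ne0$.

Now let $E_2=E_\pm$ and $E_1\ne E_2$. Put $f_j=F(E_j)/\sigma$. Then $f_2$ and $\zeta$ are real, $t\wt t\,|f_1|^2=1$, and $1/\Gamma=\wt t\,|a-tf_1|^2$. Set
\[
\phi=|\zeta-tf_1|^2=\sigma^{-2}|\omega(E_2)-\omega(E_1)|^2,\qquad d=t-\zeta/f_2 .
\]
By \eqref{e.sub}, $-1/f_2=\la h/\Gamma\ra=\wt t\,(\phi n_0+\zeta-2t\Re f_1)$. Solving for $n_0$, we find
\[
\wt t\,\phi\,n_1=d,\qquad \wt t\,\phi\,n_2=d(\zeta-\wt tf_2)+t\wt t\,|f_2-f_1|^2/f_2 .
\]
Since $\zeta+\wt\zeta=f_2+\Delta$ and $d+\wt d=-\Delta/f_2$, these formulas and their analogues with tildes give
\[
\phi\,\wt\phi\,\mathcal S=-\Delta\,|f_2-f_1|^2/f_2^2 .
\]
H\"older continuity gives $\phi,\wt\phi\le C|\Delta|$. Moreover $|f_2-f_1|^2\ge c|\Delta|$, because $\Im f_1\sim\sqrt{\kappa_{E_1}}$ and $F(E_-)$, $F(E_+)$ have opposite signs. Hence $|\mathcal S|\ge c$. By continuity this also holds when $E_1=E_2=E_\pm$.

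(iv) Take $E_1=E_2=E$, and let $\mathbf k=(\ell_2/\sigma,0)^T-m\ell$. By \eqref{e.ids}, $(x-\omega)^{-1}=m+\Gamma(k_1a+k_2q)$. It follows that
\[
(n_1,n_2)^T=\sigma\Sigma\mathbf k,\qquad \mathbf k^*\Sigma\mathbf k=\frac{|m|^2}t-|m|^2=\frac{\ell_2^2}{\sigma^2}.
\]
Using $\sigma^2|m|^2=\ell_2(1-\ell_2)$, one checks entry by entry that
\[
\frac{\Re(\mathbf k\mathbf k^*)}{\mathbf k^*\Sigma\mathbf k}=\mathbf C-\ell\ell^T,\qquad\mathbf C=\begin{pmatrix}1&\ell_1/2\\ \ell_1/2&\ell_2\end{pmatrix},
\]
where the real part is taken entrywise. By the Cauchy--Schwarz inequality, the form $\by^T(\Sigma^{-1}+\ell\ell^T-\mathbf C)\by$ is nonnegative on $\R^2$, and it vanishes only if $\by$ is a complex multiple of $(n_1,n_2)^T$. Now $\mathbf C+J\wt{\mathbf C}J=\diag(2,1)$. Thus $\mathbf P\ge0$, and a nonzero null vector would be proportional to both $(n_1,n_2)$ and $(-\wt n_1,\wt n_2)$. This would force $\mathcal S(E,E)=0$, contradicting (iii). Continuity completes the proof.
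\end{proof}

\section{Structure of the proof}\label{s.structure}

\subsection{The special combination}
For an anti-Hermitian matrix $K$, let $\partial_K$ be the derivative along $U\mapsto\mathrm e^{sK}U$ at $s=0$. Extend it complex linearly in $K$. Since $\partial_K\wt B=[K,H]-[K,A]$,
\begin{equation}\label{e.dG}
\partial_KG=[K,G]+G[K,A]G,\qquad\partial_K\lambda_j=-u_j^*[K,A]u_j .
\end{equation}
Let $\partial_{kl}$ be the derivative in the direction of the matrix unit $e_ke_l^*$. For a matrix-valued function $K=K(U)$, we set $\partial_K=\sum K_{kl}\partial_{kl}$ and $\dv K=N^{-2}\sum\partial_{kl}K_{kl}$. Invariance of the Haar measure gives $\E[f\dv K]=-N^{-2}\E[\partial_Kf]$. We use this through the following lemma, proved in the appendix.

\begin{lem}[Recursive moment estimate]\label{l.rec}
Let $\mathcal Z$ and $K$ be smooth functions of $U$ that are bounded by $N^C$, together with their derivatives. Let $\Pi\ge N^{-C}$ be deterministic. If
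\[
\dv K-\mathcal Z\prec\Pi\qquad\text{and}\qquad N^{-2}\big(|\partial_K\mathcal Z|+|\partial_K\overline{\mathcal Z}|\big)\prec\Pi^2,
\]
then $\mathcal Z\prec\Pi$.
\end{lem}

We call the quantity in the second condition the cross-term. Fix $E\in\mathcal I$. We always take
\begin{equation}\label{e.K}
K=\mathcal X+a\mathcal Xa,\qquad\text{so that}\qquad[K,A]=\sigma\,(a\mathcal Xq-q\mathcal Xa).
\end{equation}
Suppose $\mathcal X=SGR$. We have $\sum_{kl}(Xe_ke_l^*Y)_{kl}=\Tr X\Tr Y$. So, by \eqref{e.dG}, differentiating the displayed factor $G$ contributes the following to $\dv K$:
\begin{align}
\mathfrak D(S,R)&=\sum_{b=1,a}\Big(\tr(bSG)\tr\big((\sigma aG-1)Rb\big)-\tr\big(bS(\sigma Ga-1)\big)\tr(GRb)\Big)\label{e.D0}\\
&=\sigma\tr(SGa)\tr(GRq)-\sigma\tr(SGq)\tr(GRa)+\sum_{b=1,a}\big(\tr(Sb)\tr(GRb)-\tr(SGb)\tr(Rb)\big).\label{e.D1}
\end{align}
For $G=G(E\pm\ii\eta)$, define
\[
\delta_1=\tr(aG)-\frac{\ell_2}\sigma,\qquad\delta_2=\tr(qG)-\frac{\tr a-\ell_1}\sigma .
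\]
Then \eqref{e.D1} and \eqref{e.ids} give the exact identity
\begin{equation}\label{e.D2}
\mathfrak D(1,R)=\tr(GR\Gamma^{-1})+\sigma\delta_1\tr(GRq)-\sigma\delta_2\tr(GRa)-\sum_{b=1,a}\tr(Gb)\tr(Rb).
\end{equation}
By \eqref{e.ids}, the constants subtracted in $\delta_1$ and $\delta_2$ equal $\int f(x)(x-\omega(E))^{-1}\dd\mu_\alpha(x)$ for $f=a$ and $f=q$, up to $O_\prec(N^{-1})$. Theorem~\ref{t.known} therefore implies
\begin{equation}\label{e.rough}
|\delta_1|+|\delta_2|\prec\sqrt\eta+(N\eta)^{-1}.
\end{equation}

Finally, in the notation \eqref{e.S}, let $X_0=\zeta a-q$. Then $X_0h=h-a$, so $\la X_0ah\ra=n_1-1$ and $\la X_0(qh-a)\ra=n_2-\zeta$. Hence
\begin{equation}\label{e.X0}
X_0+\la X_0(qh-a)\ra\,a-\la X_0ah\ra\,q=n_2a-n_1q .
\end{equation}

\subsection{Outline of the argument}
Since $U^*HU=B+U^*AU$, every estimate has a counterpart with $A$ and $B$ exchanged. The two sides are linked by the identity
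\begin{equation}\label{e.link}
\sigma(a+\wt a)=H-E .
\end{equation}

For Theorem~\ref{t.eth}, we assume that centered overlaps are at most $\Lambda N^{-1/2}$ in mean square over blocks of $L=N^{\eps}$ indices. Lemma~\ref{l.rec} and \eqref{e.X0} give one linear relation between a trace containing $a$ and a trace containing $q$. The $B$-side gives a second relation, and the determinant of the system is $\pm\mathcal S$. We run this argument for one Green function in Section~\ref{s.one} and for two in Section~\ref{s.two}. It improves $\Lambda^2$ to $1+L^{-1/2}\Lambda^2$.

For Theorem~\ref{t.tv}, we write the density of $(u_i,v_i)$ as an explicit factor times an average of $\prod_{j\ne i}(\lambda_j-\lambda_i)^2$. The explicit factor produces the Gaussian ensemble of the theorem. The estimates of Section~\ref{s.cond} show that the logarithmic gradient of the other factor is $o(\sqrt N)$. In Section~\ref{s.gauss} we deduce from a Poincar\'e inequality that this factor is nearly constant.

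\section{Fluctuation averaging for one Green function}\label{s.one}

In this section and the next, fix $0<\eps<1/10$ and let $L=\lceil N^\eps\rceil$. For $E\in\mathcal I$, set
\[
\rho_E=\sqrt{\kappa_E}+(L/N)^{1/3},\qquad\eta_E=\frac L{N\rho_E},\qquad z_E=E+\ii\eta_E .
\]
Note that $\eta_E\le(L/N)^{2/3}\le\rho_E^2$. For energies $E_1,E_2$ we abbreviate these quantities as $\rho_j,\eta_j,z_j$, and write $G_j=G(z_j)$. By Theorem~\ref{t.known},
\begin{equation}\label{e.tr}
\tr\Im G_j\prec\rho_j,\qquad\tr|G_j|\prec1,\qquad\tr|G_j|^2\prec\rho_j/\eta_j=N\rho_j^2/L .
\end{equation}

An \emph{observable} is a matrix $Y=D$ or $Y=UDU^*$, with $D$ deterministic and of bounded norm. We set $[Y]_E=\tr(\Gamma_E(A)D)$ in the first case and $[Y]_E=\tr(\wt\Gamma_E(B)D)$ in the second. We call $Y$ \emph{centered at $E$} if $|[Y]_E|\le C\eta_E$. For example, $Y-[Y]_E$, $a$, $q$, $\wt a$ and $\wt q$ are centered at $E$.

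We work under the following hypothesis on a deterministic parameter $1\le\Lambda^2\le N/L$:
\begin{equation}\label{e.H}
\tr(\Im G_1\,Y\,\Im G_2\,Y^*)\prec\rho_1\rho_2\Lambda^2\qquad\text{for all $E_1,E_2\in\mathcal I$ and all $Y$ centered at $E_1$.}
\end{equation}
It holds for $\Lambda^2=N/L$, since $\|\Im G_2\|\le N\rho_2/L$. From now until the end of Section~\ref{s.two}, the objects \eqref{e.defs} are evaluated at $E_1$.

\begin{pro}\label{p.one}
Assume \eqref{e.H}. Then, at $z=z_1$,
\[
|\delta_1|+|\delta_2|\prec\theta,\qquad\text{where}\quad\theta=\frac{\rho_1\Lambda}{\sqrt{NL}}+\eta_1 .
\]
\end{pro}

We first draw some consequences from \eqref{e.H}. Split $\{1,\dots,N\}$ into blocks of between $L$ and $2L$ consecutive indices. For an observable $Y$, put $Y^\circ_{kl}=u_k^*Yu_l-\delta_{kl}[Y]_{\gamma_k}$. Let $W_j$ stand for either $|G_j|^{1/2}$ or $(\Im G_j/\rho_j)^{1/2}$. In both cases $\tr W_j^2\prec1$.

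\begin{lem}\label{l.block}
Assume \eqref{e.H}. For every observable $Y$ and all blocks $I,I'$,
\begin{equation}\label{e.block}
\sum_{k\in I,\,l\in I'}|Y^\circ_{kl}|^2\prec\frac{L^2\Lambda^2}N .
\end{equation}
If $Y$ is centered at $E_1$, then
\begin{equation}\label{e.HS}
\|W_1YW_2\|_2+\|W_2YW_1\|_2\prec\Lambda .
\end{equation}
\end{lem}

\begin{proof}
For all $E,E'\in\mathcal I$ we have $\eta_{E'}\le2|E'-z_E|$. Indeed, either $\rho_E\le2\rho_{E'}$, or $|E-E'|\ge(\rho_E-\rho_{E'})^2\ge\eta_{E'}$.

For each block $I$, let $E_I$ be one of its quantiles. For $k\in I$, the square root behavior of the density gives $\eta_{\gamma_k}\sim\eta_{E_I}$ and $|\gamma_k-E_I|\le C\eta_{E_I}$. Rigidity gives $|\lambda_k-\gamma_k|\prec L^{-2/3}\eta_{E_I}$. So, with overwhelming probability,
\begin{equation}\label{e.comp}
|\lambda_k-z_E|\sim|\gamma_k-z_E|\sim|E_I-z_E|\qquad(k\in I,\ E\in\mathcal I).
\end{equation}
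Apply \eqref{e.H} at the energies $E_I,E_{I'}$ to $Y-[Y]_{E_I}$. This bounds the sum of its squared entries over $I\times I'$ by
\[
O_\prec\big(N\eta_{E_I}\eta_{E_{I'}}\rho_{E_I}\rho_{E_{I'}}\Lambda^2\big)=O_\prec(L^2\Lambda^2/N).
\]
By Proposition~\ref{p.det}(ii), replacing $[Y]_{E_I}$ with $[Y]_{\gamma_k}$ costs at most $CL\eta_{E_I}^2\le CL^2/N$. This proves \eqref{e.block}.

By \eqref{e.comp}, the eigenvalues of $W_j$ vary by a bounded factor within a block. Summing \eqref{e.block}, we see that $Y^\circ$ contributes $O_\prec(\Lambda^2\tr W_1^2\tr W_2^2)$ to the squared norms in \eqref{e.HS}. The remaining diagonal part $Y^{\mathrm d}$ has entries
\begin{equation}\label{e.diag}
|[Y]_{\gamma_k}|\le C(|\gamma_k-E_1|+\eta_1)\le C|\lambda_k-z_1|.
\end{equation}
Hence $\|W_1Y^{\mathrm d}\|\le C$, and this part contributes $O_\prec(1)$.
\end{proof}

We will use two factorizations, in which $O$ denotes a matrix of bounded norm:
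\begin{equation}\label{e.fac}
G_j=W_jOW_j,\qquad\qquad G_j=\sqrt{\rho_j/\eta_j}\;W_jO=\sqrt{\rho_j/\eta_j}\;OW_j .
\end{equation}
The first uses $W_j=|G_j|^{1/2}$. The second uses the other choice of $W_j$, together with $|G_j|^2=\Im G_j/\eta_j$. Both also hold with $G_j^*$ or $\Im G_j$ on the left side.

\begin{proof}[Proof of Proposition \ref{p.one}]
Take $E_2=E_1$ and drop the index. Suppose that $|\delta_1|+|\delta_2|\prec\theta'$. By \eqref{e.rough} this is true for $\theta'=1$. Let $\mathcal X=GX_0\Gamma$ and $\mathcal Z=n_2\delta_1-n_1\delta_2$.

By \eqref{e.ids},
\[
\tr(GX_0)=\frac{\ell_2}\sigma\la X_0a\ra+\zeta\delta_1-\delta_2+O_\prec(N^{-1}),\qquad\tr(X_0\Gamma)\prec N^{-1}.
\]
The local law gives $\sigma\tr(GX_0\Gamma f)=\la X_0fh\ra+O_\prec(L^{-1})$ for $f=a,q$. Inserting these in \eqref{e.D2} and using \eqref{e.X0}, we obtain
\[
\dv K=\mathcal Z+O_\prec(\theta'/L+N^{-1}).
\]

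Up to a constant, $\mathcal Z$ and $\overline{\mathcal Z}$ have the form $\tr(G'Y)$, with $G'\in\{G,G^*\}$ and $Y$ centered. The first term of $\partial_KG'$ in \eqref{e.dG} contributes at most $C\tr|G|^2$ to their derivatives. By \eqref{e.K}, the second term gives traces $\tr(Y'GOG'YG')$ with $Y'\in\{a,q\}$. Use the second factorization in \eqref{e.fac} for the two factors next to $O$, and the first for the last factor. Then \eqref{e.HS} bounds the trace by $O_\prec(\Lambda^2\rho/\eta)$. So the cross-term is $O_\prec(\rho^2\Lambda^2/(NL))$, and Lemma~\ref{l.rec} gives
\[
n_2\delta_1-n_1\delta_2\prec\theta+\theta'/L,\qquad\text{and likewise}\qquad\wt n_2\wt\delta_1-\wt n_1\wt\delta_2\prec\theta+\theta'/L .
\]

From \eqref{e.link} and $(H-E)G=1+\ii\eta G$, we get
\[
\tr(\wt aG)=-\tr(aG)+\sigma^{-1}+O_\prec(\eta),\qquad\tr(\wt aG\wt a)=\tr(aGa)+\sigma^{-1}\tr(\wt a-a)+O_\prec(\eta).
\]
Since $\wt\ell_1=\ell_1$ and $\wt\ell_2=1-\ell_2$, this says that $\wt\delta_1=-\delta_1+O_\prec(\eta)$ and $\wt\delta_2=\delta_2+O_\prec(\eta)$. The resulting linear system for $(\delta_1,\delta_2)$ has determinant $-\mathcal S(E,E)$. By Proposition~\ref{p.det}(iii), we may therefore replace $\theta'$ with $\theta+\theta'/L$. A bounded number of iterations completes the proof.
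\end{proof}

\section{Optimal fluctuation averaging for two Green functions}\label{s.two}

Fix $E_1,E_2\in\mathcal I$ and an observable $Y$ centered at $E_1$. In this section, ``centered'' always refers to $E_1$. Let $\Phi=\Im G_1$, and let $(\Psi,\varpi)$ be either $(G_2^*,1)$ or $(\Im G_2,\rho_2)$. Thus $\Phi=\rho_1W_1^2$ and $|\Psi|=\varpi W_2^2$. We set
\[
T(X)=\tr(\Phi Y\Psi X),\qquad\Pi=\rho_1\varpi\big(1+L^{-1/2}\Lambda^2\big).
\]
For centered $X$, \eqref{e.HS} gives the a priori bound
\begin{equation}\label{e.apriori}
T(X)\prec\rho_1\varpi\Lambda^2 .
\end{equation}
The main result of this section improves it.

\begin{pro}\label{p.two}
Assume \eqref{e.H}. Then $T(X)\prec\Pi$ for every centered observable $X$.
\end{pro}

\begin{proof}[Proof of Theorem \ref{t.eth}]
Take $\Psi=\Im G_2$ and $X=Y^*$. Proposition~\ref{p.two} shows that \eqref{e.H} remains true with $1+L^{-1/2}\Lambda^2$ in place of $\Lambda^2$. After $O(1/\eps)$ steps it holds with $\Lambda=1$. Then \eqref{e.block} gives $Y^\circ_{kl}\prec LN^{-1/2}$ for every observable $Y$. Since $\eps$ is arbitrary, the theorem follows.
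\end{proof}

For a deterministic centered $X$, define $K$ by \eqref{e.K} with $\mathcal X=\Phi Y\Psi X\Gamma$. Proposition~\ref{p.two} follows from the next two lemmas, whose proofs we postpone.

\begin{lem}\label{l.div}
Assume \eqref{e.H}. If $\Psi=G_2^*$, put $G'=G_2^*$. If $\Psi=\Im G_2$, put $G'=G_2$ and assume that Proposition~\ref{p.two} is known for $\Psi=G_2^*$. Then
\begin{equation}\label{e.div}
\dv K=T(X)+T(a)\tr\big(X\Gamma(\sigma qG'-a)\big)-\sigma T(q)\tr(X\Gamma aG')+O_\prec(\Pi).
\end{equation}
Moreover,
\begin{equation}\label{e.Tlink}
T(\wt a)=-T(a)+O_\prec(\Pi),\qquad T(\wt q)=T(q)-\Delta T(a)+O_\prec(\Pi).
\end{equation}
\end{lem}

\begin{lem}[Cross-term]\label{l.cross}
Assume \eqref{e.H}. Let $X'$ be deterministic and centered, and let $\mathcal Z=T(X')$. Then $N^{-2}(|\partial_K\mathcal Z|+|\partial_K\overline{\mathcal Z}|)\prec\Pi^2$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{p.two}]
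We treat $\Psi=G_2^*$ first and $\Psi=\Im G_2$ afterwards. The argument is written for the second case. In the first case, $\zeta$, $h$, $n_1$, $n_2$ and their analogues with tildes are replaced by their complex conjugates.

Take $X=X_0$. By the local law, the coefficients of $T(a)$ and $T(q)$ in \eqref{e.div} are $\la X_0(qh-a)\ra$ and $-\la X_0ah\ra$, up to $O_\prec(L^{-1})$. By \eqref{e.apriori} and \eqref{e.X0},
\[
\dv K=T(n_2a-n_1q)+O_\prec(\Pi).
\]
Lemmas~\ref{l.rec} and~\ref{l.cross}, and their counterparts on the $B$-side, yield
\[
n_2T(a)-n_1T(q)\prec\Pi,\qquad\wt n_2T(\wt a)-\wt n_1T(\wt q)\prec\Pi .
\]
By \eqref{e.Tlink}, this is a linear system for $T(a)$ and $T(q)$ with determinant $-\mathcal S(E_1,E_2)$. Hence $T(a)$, $T(q)$, $T(\wt a)$ and $T(\wt q)$ are all $O_\prec(\Pi)$.

For a general deterministic centered $X$, \eqref{e.div} and \eqref{e.tr} now give $\dv K=T(X)+O_\prec(\Pi)$. The same two lemmas show that $T(X)\prec\Pi$. The case $X=UDU^*$ follows by symmetry.
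\end{proof}

\begin{proof}[Proof of Lemma \ref{l.div}]
We claim that, for $G\in\{G_1,G_1^*\}$ and any observable $X''$, centered or not,
\begin{equation}\label{e.err}
\theta\,|\tr(GY\Psi X'')|\prec\Pi .
\end{equation}
By \eqref{e.HS}, the centered part of $X''$ contributes $O_\prec(\varpi\Lambda^2)$ to the trace. For the scalar part, \eqref{e.block} shows that the mean of $|Y^\circ_{kk}|$ over a block is $O_\prec(\Lambda\sqrt{L/N})$. Together with \eqref{e.comp}, \eqref{e.diag} and \eqref{e.tr}, this gives
\[
\tr(GY\Psi)\prec\tr|\Psi|+\Lambda\sqrt{L/N}\,\tr\big(|G_1||G_2|\big)\prec\varpi+\Lambda\sqrt{N/L}\,\rho_1\rho_2 .
\]
Since $\theta\le C\min(\rho_1/L,\,\Lambda/\sqrt N)$ and $\rho_2\le C\varpi$, the claim follows.

We now differentiate the three random factors of $\mathcal X$. For $\Phi=(G_1-G_1^*)/(2\ii)$, use \eqref{e.D2} with $R=Y\Psi X\Gamma$. The first term gives $T(X)$. The terms containing $\delta_1$ and $\delta_2$ are $O_\prec(\Pi)$, by Proposition~\ref{p.one} and \eqref{e.err}. The last sum is at most $C\tr\Phi\tr|\Psi|\prec\Pi$.

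The factor $Y$ contributes only if $Y=UDU^*$. In that case $\partial_KY=[K,Y]$, and the contribution is again at most $C\tr\Phi\tr|\Psi|$.

For $\Psi$, use \eqref{e.D1} with $S=\Phi Y$ and $R=X\Gamma$. The terms containing $\tr(Sb)$ are at most $C\tr\Phi\tr|\Psi|$. The term $T(1)\tr(X\Gamma)$ is covered by \eqref{e.err}, because $|\tr X\Gamma|\le C\eta_1\le C\theta$. If $\Psi=G_2^*$, the remaining terms are exactly those in \eqref{e.div}. If $\Psi=\Im G_2$, taking the difference of the formulas for $G_2$ and $G_2^*$ also produces terms
\[
\pm\sigma\tr(\Phi YG_2^*f)\,\tr(\Im G_2\,X\Gamma f'),\qquad\{f,f'\}=\{a,q\}.
\]
These are $O_\prec(\Pi)$ by the case $\Psi=G_2^*$ of Proposition~\ref{p.two}. This proves \eqref{e.div}.

For \eqref{e.Tlink}, note that $\wt a\Phi=-a\Phi+\sigma^{-1}\eta_1\Re G_1$ by \eqref{e.link}. So \eqref{e.err} gives $T(\wt a)=-T(a)+O_\prec(\Pi)$ and $T(\wt a^2)=-T(\wt aa)+O_\prec(\Pi)$. Using \eqref{e.link} once more,
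\[
-T(\wt aa)=T(a^2)-\Delta T(a)-\sigma^{-1}\tr\big(\Phi Y\Psi(H-E_2)a\big).
\]
If $\Psi=G_2^*$, the last trace is at most $C\tr\Phi$. If $\Psi=\Im G_2$, it equals $\eta_2\tr(\Phi Y\Re G_2\,a)\prec\eta_2\rho_1\Lambda^2$, and $\eta_2\le\rho_2/L$. In both cases it is $O_\prec(\Pi)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.cross}]
We treat $\mathcal Z$; the terms arising from $\overline{\mathcal Z}=\tr(\Phi X'^*\Psi^*Y^*)$ have the same form. By \eqref{e.fac} and \eqref{e.HS},
\[
\|\Phi Y\Psi\|_2+\|\Psi X'\Phi\|_2\prec\Lambda N\rho_1\rho_2/L .
\]
The commutator $[K,G]$ in \eqref{e.dG}, and $\partial_KY$, give terms $\tr(KS)$, where $S$ is a cyclic rotation of the product $\Phi Y\Psi X'$. By the Cauchy--Schwarz inequality, $N^{-2}\tr(KS)\prec(\Lambda\rho_1\rho_2/L)^2\le C\Pi^2$.

The other terms contain $[K,A]$. By \eqref{e.K}, they are bounded multiples of
\begin{equation}\label{e.chain}
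\tr\big(Y_1\,\Phi\,Y\,\Psi\,O\,G\,Y_2\,\Xi\,Y_3\,G\big),\qquad Y_1\in\{a,q\},\quad\{Y_2,Y_3\}=\{Y,X'\},\quad G\in\{G_j,G_j^*\}.
\end{equation}
Here either $j=1$ and $\Xi=\Psi$, or $j=2$ and $\Xi=\Phi$. The centered factor $Y_1$ is the gain from the special combination.

Apply the second factorization in \eqref{e.fac} to the two factors next to $O$, and the first to the last $G$. Write $\Phi=\rho_1W_1^2$ and, if $\Xi=\Psi$, write $\Xi=\varpi W_2OW_2$. Each of the four centered observables now stands between two weights, at least one of which belongs to $E_1$. So \eqref{e.HS} applies to each. For any four matrices, $|\tr(S_1S_2S_3S_4)|\le N\prod_s\|S_s\|_2$. Therefore $N^{-2}$ times \eqref{e.chain} is
\[
O_\prec\Big(\frac{\Lambda^4}N\,\rho_1\varpi\sqrt{\frac{\rho_1\rho_2}{\eta_1\eta_2}}\Big)\quad\text{if }j=1,\qquad\quad O_\prec\Big(\frac{\Lambda^4}N\,\rho_1^2\,\frac{\rho_2}{\eta_2}\Big)\quad\text{if }j=2 .
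\]
Both are $O_\prec(\rho_1^2\varpi^2\Lambda^4/L)$, as required.
\end{proof}

\section{Conditioning on one eigenvector}\label{s.cond}

From now on we fix the index $i$ and evaluate \eqref{e.defs} at $\gamma_i$. We also fix a small $\eps>0$. Constants in exponents $C\eps$ do not depend on $\eps$.

For unit vectors $u$ and $v$, set
\[
\lambda=u^*Au+v^*Bv,\qquad s=\|(A-u^*Au)u\|,\qquad w=s^{-1}(A-u^*Au)u,
\]
and define $\wt s,\wt w$ in the same way from $B$ and $v$. Let $\Theta$ be the set of pairs $(u,v)$ such that
\[
|\lambda-\gamma_i|\le N^{-2/3+2\eps}\hat\imath^{-1/3},\qquad|u^*\Gamma bb'u-\mathbf M_{bb'}|\le N^{-1/2+2\eps}\quad(b,b'\in\{1,a,q\}),
\]
and such that the analogous bounds hold for $v$ and $B$. On $\Theta$ we have $s\sim1$, and $u,Au,A^2u$ are linearly independent. By Theorems~\ref{t.eth} and~\ref{t.known}(c), $(u_i,v_i)\in\Theta$ with overwhelming probability. We denote this event by $\Theta$ as well. Let
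\[
g=\min_{j\ne i}|\lambda_j-\lambda_i|,\qquad\Theta'=\Theta\cap\{g\ge N^{-2}\}.
\]
The spectrum is almost surely simple by Lemma~\ref{l.simple}. The goal of this section is the following bound.

\begin{pro}\label{p.cond}
Uniformly in measurable functions $x=x(u_i,v_i)\in\C^N$ with $\|x\|\le1$,
\[
\E\Big[\one_{\Theta'}\sum_{j\ne i}\frac{|x^*u_j|+|x^*v_j|}{|\lambda_j-\lambda_i|}\Big]\le N^{7/8+C\eps}.
\]
\end{pro}

Let $\nu_{u,v}$ be the invariant probability measure on $\{U:Uv=u,\ U\wt w=-w\}$, a coset of a unitary group of dimension $N-2$. If $s=\wt s$, then $Hu=\lambda u$ on this set. We write $H_\perp$ for the restriction of $H$ to $u^\perp$. Below, $\delta(\cdot)$ denotes the measure on a level set given by the coarea formula.

\begin{lem}\label{l.KR}
On $\Theta$, the sum over $k$ of the laws of $(u_k,v_k,U)$ is
\begin{equation}\label{e.KR}
c_N\,\delta(s^2-\wt s^2)\,s^{-2(N-2)}\,\dd u\,\dd v\;\det(H_\perp-\lambda)^2\,\nu_{u,v}(\dd U),
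\end{equation}
where $\dd u$ and $\dd v$ are uniform on the unit sphere. The law of $(u_i,v_i,U)$ is obtained by inserting the indicator $\one_i$ that $H_\perp$ has exactly $i-1$ eigenvalues below $\lambda$.
\end{lem}

\begin{proof}
For fixed $U$, the vector field $u\mapsto(1-uu^*)Hu$ on projective space vanishes exactly at the eigenvectors. Its differential there is the complex linear map $H_\perp-\lambda$, whose real Jacobian is $\det(H_\perp-\lambda)^2$. By the coarea formula, the measure in question is proportional to
\[
\delta\big((1-uu^*)Hu\big)\det(H_\perp-\lambda)^2\,\dd u\,\dd U .
\]
Now fix $u$. Then $v=U^*u$ is uniform. Given $v$, the vector $U\wt w$ is uniform on the unit sphere of $u^\perp\cong\C^{N-1}$. Since $(1-uu^*)Hu=sw+\wt s\,U\wt w$, the density of this vector at zero is a constant times $\delta(s^2-\wt s^2)s^{-2(N-2)}$. Given also $U\wt w=-w$, the law of $U$ is $\nu_{u,v}$. The level set $\{\wt s=s\}$ is regular on $\Theta$, because $v,Bv,B^2v$ are linearly independent.
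\end{proof}

Let $Q$ be the orthogonal projection onto $\{u_i,Au_i\}^\perp$, and let $P=1-Q$. By Theorem~\ref{t.eth},
\begin{equation}\label{e.Pu}
\|Pu_j\|+\|PAu_j\|\prec N^{-1/2}\qquad(j\ne i).
\end{equation}
By rigidity,
\begin{equation}\label{e.sums}
\sum_{j\ne i}|\lambda_j-\lambda_i|^{-k}\prec g^{-k}+N^k\qquad(k=1,2).
\end{equation}

\begin{lem}[Level repulsion]\label{l.rep}
We have $\E[\one_{\Theta'}g^{-2}]\le N^{2+C\eps}$ and $\P(g\le2N^{-2})\le N^{-1}$.
\end{lem}

\begin{proof}
Fix $(u,v)$ and a unit vector $y\perp u,w$. The measure $\nu_{u,v}$ is invariant under $U\mapsto RU$, where $R=\mathrm e^{\ii\tau yy^*}$. For matrices $A',B'$ on $u^\perp$ we have $\det(A'+RB'R^*)=\mathrm e^{-\ii\tau}\det(A'R+RB')$. The last matrix differs from $A'+B'$ by $\mathrm e^{\ii\tau}-1$ times a matrix of rank at most two. So $\det(H_\perp-\lambda)$ is a trigonometric polynomial of degree at most one in $\tau$. In particular, the $L^2$ norm of its derivative is at most its own $L^2$ norm.

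By \eqref{e.dG}, its logarithmic derivative is $-\ii y^*[A,G_\perp]y$, where $G_\perp=(H_\perp-\lambda)^{-1}\oplus0$. For any matrix $S$, the average of $|y^*Sy|^2$ over $y$ is at least $N^{-2}\|QSQ\|^2$. Integrating against \eqref{e.KR} and using rigidity, we obtain
\begin{equation}\label{e.fisher}
\E\big[\one_\Theta\|Q[A,G_\perp]Q\|^2\big]\le N^2\,\E\,\#\{k:(u_k,v_k)\in\Theta\}\le N^{2+C\eps}.
\end{equation}

Let $j=i\pm1$ realize the gap $g$. Then $[a,G_\perp]u_j=\pm g^{-1}au_j-G_\perp au_j$. By Theorem~\ref{t.eth}, \eqref{e.Pu} and \eqref{e.sums},
\[
\|Qau_j\|=1+O_\prec(N^{-1/2}),\qquad\|G_\perp au_j\|+\|[a,G_\perp]Pu_j\|\prec N^{-1/2}(g^{-1}+N).
\]
Hence $g^{-1}\le C\|Q[A,G_\perp]Q\|+N$ with overwhelming probability. Both claims now follow from \eqref{e.fisher}.
\end{proof}

Let $\chi=\chi(g)\in[0,1]$ be a smooth cutoff that vanishes for $g\le N^{-2}$, equals $1$ for $g\ge2N^{-2}$, and satisfies $|\chi'|\le CN^2$. We set
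\[
\varphi=\chi\,\one_i\det(H_\perp-\lambda)^2,\qquad\varphi_0=\one(g\ge N^{-2})\,\one_i\det(H_\perp-\lambda)^2 .
\]
The function $\varphi$ is Lipschitz, since $\one_i$ jumps only where $\chi=0$. Along any variation that keeps $\lambda$ fixed, we have almost everywhere
\begin{equation}\label{e.dphi}
|\partial\varphi|\le C\varphi_0\sum_{j\ne i}\frac{|\partial\lambda_j|}{|\lambda_j-\lambda_i|}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{p.cond}]
By symmetry it suffices to treat $x^*u_j$, and we may assume $x\perp u_i$. Let $\eta=N^{-1/2}$, $z=\gamma_i+\ii\eta$ and $G=G(z)$. By Theorem~\ref{t.eth} and Proposition~\ref{p.det}(ii), for every $j$,
\begin{equation}\label{e.Gau}
\|G^*au_j\|^2+\|G^*qu_j\|^2\prec\tr|G|^2+\frac{|\gamma_j-\gamma_i|^2}{|\lambda_j-z|^2}\prec\frac1\eta .
\end{equation}

Let $K_0$ be the special combination \eqref{e.K} for $\mathcal X=GR$ with $R=xx^*\Gamma$, and let $K=QK_0Q$. For fixed $(u,v)$, the measure $\nu_{u,v}$ is invariant under the unitary group of the range of $Q$. Hence
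\begin{equation}\label{e.ibp}
\int\varphi\,\sum_{k,l}\partial_{kl}K_{kl}\,\dd\nu_{u,v}=-\int\partial_K\varphi\,\dd\nu_{u,v},
\end{equation}
where the indices refer to an orthonormal basis of that range.

The quantity $N^{-1}\sum\partial_{kl}K_{kl}$ is $N$ times the expression \eqref{e.D0} for $S=1$, with $Q$ inserted on the left in every trace. We remove these projections. Removing $Q$ from the traces without $R$ costs $O(N^{-1}\eta^{-2})=O(1)$. Removing it from the traces with $R$ costs $O_\prec(1+\|PGx\|+\|PAGx\|)$. This is $O_\prec(\eta^{-1/2})$, by \eqref{e.Gau} for $j=i$ and because $u_i^*Gx=0$. Now \eqref{e.D2} and \eqref{e.rough} give
\begin{equation}\label{e.left}
\frac1N\sum_{k,l}\partial_{kl}K_{kl}=x^*Gx+O_\prec(\eta^{-1/2}).
\end{equation}

For the right side of \eqref{e.ibp}, we use \eqref{e.Pu} and $\|K_0\|\le C/\eta$, and then \eqref{e.K} and \eqref{e.Gau}. For $j\ne i$ this gives
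\[
|\partial_K\lambda_j|\prec|u_j^*[K_0,A]u_j|+N^{-1/2}\eta^{-1}\prec\eta^{-1/2}.
\]
Integrate \eqref{e.ibp} over $(u,v)\in\Theta$ as in Lemma~\ref{l.KR}. All quantities are polynomially bounded on $\Theta'$, so the exceptional events are negligible. By \eqref{e.left}, \eqref{e.dphi}, \eqref{e.sums} and Lemma~\ref{l.rep}, we obtain $|\E[\one_\Theta\chi\,x^*Gx]|\le N^{C\eps}\eta^{-1/2}$. Take the imaginary part and multiply by $\eta$. Since $\P(\chi\ne1)\le N^{-1}$,
\[
\E\Big[\one_\Theta\sum_j\frac{\eta^2|x^*u_j|^2}{|\lambda_j-z|^2}\Big]\le N^{-1/4+C\eps}.
\]
On the other hand, $|\lambda_i-z|\le2\eta$ on $\Theta$. So \eqref{e.sums} and Lemma~\ref{l.rep} give
\[
\E\Big[\one_{\Theta'}\sum_{j\ne i}\frac{|\lambda_j-z|^2}{\eta^2|\lambda_j-\lambda_i|^2}\Big]\le CN\eta^{-2}+N^{2+C\eps}\le N^{2+C\eps}.
\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{Gaussian approximation of the eigenvectors}\label{s.gauss}

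We use Pisier's $L^1$ Poincar\'e inequality \cite{Pis}. It states that, for the standard Gaussian measure $\mathsf G$ in any dimension and any Lipschitz function $f$,
\begin{equation}\label{e.pisier}
\int\Big|f-\int f\,\dd\mathsf G\Big|\,\dd\mathsf G\le\sqrt{\pi/2}\int|\nabla f|\,\dd\mathsf G .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t.tv}]
We identify a polynomial $p=p_0+p_1a+p_2q$ with its coefficient vector, and write $p^\circ=1/\Gamma=(1,\ell)$. Let $r=N^{-1/2+\eps}$.

\smallskip
\noindent\textbf{Step 1: Gaussian coordinates.} Call $\xi\in\C^N$ \emph{$r$-typical} if $|N^{-1}\xi^*\Gamma^2bb'\xi-\mathbf M_{bb'}|\le r$ for $b,b'\in\{1,a,q\}$. A standard Gaussian vector is $r$-typical with overwhelming probability.

For $u=(Np(A))^{-1/2}\xi$, equation \eqref{e.constraint} says that $p$ is a critical point of the function $p\cdot(1,\by)-N^{-1}\xi^*\log p(A)\,\xi$. Suppose that $\xi$ is $2r$-typical and $|\by|\le Cr$. This function is then strictly convex on $\{p(A)>0\}$. At $p^\circ$ its gradient is $O(r)$ and its Hessian is $\mathbf M+O(r)$, and its third derivatives are bounded nearby. So there is exactly one solution $p$. It satisfies $|p-p^\circ|\le Cr$ and depends smoothly on $(\by,\xi)$, and
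\begin{equation}\label{e.lip}
\|\dd u\|\le C\big(|\dd\by|+N^{-1/2}\|\dd\xi\|\big).
\end{equation}
As $\eps$ is arbitrary, this proves the last assertion of the theorem.

Let $\pi_\by(\dd u)=\delta\big((u^*u,u^*au,u^*qu)-(1,\by)\big)\dd u$ on $\C^N$. For fixed $\by$, the change of variables $\xi=(Np(A))^{1/2}u$ reads
\begin{equation}\label{e.jac}
\dd\xi=\det\big(Np(A)\big)\,\mathcal J\,\dd p\,\pi_\by(\dd u),\qquad\mathcal J=\det\big(u^*bb'p(A)^{-1}u\big)_{b,b'}=\det\mathbf M+O(r).
\end{equation}
Indeed, for fixed $\xi$, the integral over $p$ of $\mathcal J$ times the delta function is one. Insert this integral, and then substitute $u$ for $\xi$ at fixed $p$.

\smallskip
\noindent\textbf{Step 2: The density in these coordinates.} For the actual eigenvector, put $\by=(u_i^*au_i,u_i^*qu_i)$ and $e=(\lambda_i-\gamma_i)/\sigma$. The constraint $s=\wt s$ determines the corresponding quantities for $v_i$:
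\[
\wt\by=(e-y_1,\;y_2-2ey_1+e^2),\qquad s^2=\sigma^2(1+y_2-y_1^2).
\]
By Lemma~\ref{l.KR}, the law of $(u_i,v_i)$ on $\Theta$, weighted by $\chi$, is proportional to
\begin{equation}\label{e.law}
(1+y_2-y_1^2)^{-(N-2)}\,\mathcal W(u,v)\,\dd e\,\dd\by\,\pi_\by(\dd u)\,\wt\pi_{\wt\by}(\dd v),\qquad\mathcal W=\int\varphi\,\dd\nu_{u,v}.
\end{equation}

Let $\mathbf h$ and $\wt{\mathbf h}$ be standard Gaussian vectors in $\R^3$, independent of each other and of everything else. Define
\[
p=p^\circ-\mathbf M^{-1}(0,\by)+(N\mathbf M)^{-1/2}\mathbf h,\qquad\xi=(Np(A))^{1/2}u_i,
\]
and define $\wt p,\wt\xi$ in the same way from $B$, $v_i$ and $\wt\by$. We discard the negligible event that $p(A)$ or $\wt p(B)$ is not positive. Put $Z=((N\mathbf P)^{1/2}\by,\xi,\wt\xi)$, and let $\mathsf G$ be the standard Gaussian measure on $\R^2\times\C^{2N}$.

Choose a Lipschitz cutoff $\vartheta(Z)\in[0,1]$ with $|\nabla\vartheta|\le C$. We require that $\vartheta=1$ when $|\by|\le r$ and $\xi,\wt\xi$ are $r$-typical, and that $\vartheta=0$ unless the same holds with $2r$. By Theorem~\ref{t.eth}, $\vartheta=1$ near $Z$ with overwhelming probability. We restrict $e$ to the interval allowed in $\Theta$. On the support of $\vartheta$, Step 1 then recovers $(u,v)\in\Theta$ and $(\mathbf h,\wt{\mathbf h})$ from $(e,Z)$.

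We have $\|\xi\|^2=Np\cdot(1,\by)$. In the basis $(1/\Gamma,a,q)$, the Gram matrix $\mathbf M$ becomes $\diag(1,\Sigma)$. So $(0,\by)^T\mathbf M^{-1}(0,\by)=\by^T(\Sigma^{-1}+\ell\ell^T)\by$. Expanding $\log\det p(A)$ to second order around $p^\circ$ and completing the square, we find
\[
-\tfrac12|\mathbf h|^2-\log\det p(A)=\text{const}-\|\xi\|^2+N\ell\cdot\by-\tfrac N2\by^T(\Sigma^{-1}+\ell\ell^T)\by+O(N^{-1/2+C\eps}).
\]
The same holds with tildes. Furthermore, $\wt\by=J\by+O(|e|)$, and
\[
\ell\cdot\by+\wt\ell\cdot\wt\by-\log(1+y_2-y_1^2)=\ell_1e+y_1^2+\tfrac12y_2^2+O(|e|r+r^3).
\]
So the terms linear in $\by$ cancel, and the quadratic terms add up to $-\frac N2\by^T\mathbf P\by$. Note that $N|e|r\le N^{-1/6+C\eps}$. Combining \eqref{e.jac} and \eqref{e.law}, we conclude that the law of $(e,Z)$, weighted by $\chi\vartheta$, is
\begin{equation}\label{e.dens}
\big(1+O(N^{-1/7})\big)f_e(Z)\,\dd e\,\mathsf G(\dd Z),\qquad f_e=c(e)\,\vartheta\,\mathcal W(u,v),
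\end{equation}
with a deterministic factor $c(e)>0$. By Lemma~\ref{l.rep}, its total mass is $1-O(N^{-1})$. This computation does not involve $\varphi$. It therefore remains valid when $\varphi$ is replaced by any other function integrated against $\nu_{u,v}$.

\smallskip
\noindent\textbf{Step 3: The gradient of $f_e$.} Fix $e$, and move $Z$ at unit speed in the direction of $\nabla\mathcal W$. By \eqref{e.lip}, the vectors $u,w,v,\wt w$ move at speed at most $CN^{-1/2}$.

Choose unitary matrices $R_\tau$, with $R_0=1$, that carry the initial pair $(u,w)$ to its position at time $\tau$. We may choose them so that $K=\dot R_0$ satisfies $QKQ=0$, and then $\|K\|\le CN^{-1/2}$. Choose $\wt R_\tau$ and $\wt K$ in the same way for $(v,\wt w)$. The map $U\mapsto R_\tau U\wt R_\tau^*$ transports $\nu_{u,v}$ to the corresponding measure at time $\tau$. Along this path $\lambda$ is constant, and
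\[
\dot\lambda_j=-u_j^*[K,A]u_j-v_j^*[\wt K,B]v_j .
\]
Since $K=KP+PKQ$, the matrix $\sqrt NK$ is a sum of four terms of the form $xu^*$, $xw^*$, $ux^*$, $wx^*$ with bounded vectors $x$. So \eqref{e.Pu} and its counterpart for $v_j$ give
\[
|\dot\lambda_j|\prec\frac1N\sum_x\big(|x^*u_j|+|x^*v_j|\big)\qquad(j\ne i).
\]
The sum runs over boundedly many bounded vectors, which are functions of $(u,v,\mathbf h,\wt{\mathbf h})$.

We now use \eqref{e.dphi}, and apply Proposition~\ref{p.cond} conditionally on $(\mathbf h,\wt{\mathbf h})$. Together with \eqref{e.dens}, this yields
\[
\iint|\nabla f_e|\,\dd\mathsf G\,\dd e\le2\,\E|\nabla\vartheta(Z)|+C\,\E\Big[\one_{\Theta'}\vartheta\sum_{j\ne i}\frac{|\dot\lambda_j|}{|\lambda_j-\lambda_i|}\Big]\le N^{-1/8+C\eps}.
\]

Apply \eqref{e.pisier} for each $e$. It shows that the law of $(e,Z)$ is within $N^{-1/8+C\eps}$, in total variation, of the product of the law of $e$ with $\mathsf G$. For small $\eps$ this is less than $\frac12N^{-1/9}$. With overwhelming probability, $u_i$ is the function of $(\by,\xi)$ constructed in Step 1. A maximal coupling therefore gives \eqref{e.tv}.
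\end{proof}

\begin{proof}[Proof of Corollary \ref{c.main}]
We may replace $u_i$ by the right side $u$ of \eqref{e.tv}. Write $p-p^\circ=\sum_bd_b\,b$, where $b$ runs over $1,a,q$ and $d_b\prec N^{-1/2}$. Then, in operator norm,
\begin{equation}\label{e.exp}
p(A)^{-1/2}=\Gamma^{1/2}-\tfrac12\sum_bd_b\,\Gamma^{3/2}b+O_\prec(N^{-1}).
\end{equation}
Hence $\sqrt Nx^*u=x^*\Gamma^{1/2}\xi+O_\prec(N^{-1/2})$, which proves (i).

Next, $N|u(k)|^2/\Gamma_{kk}=|\xi_k|^2(1+O_\prec(N^{-1/2}))$, and the $|\xi_k|^2$ are independent standard exponential variables. This proves (ii).

For (iii), the choice of $\pi_0,\pi_1,\pi_2$ gives $\tr(\Gamma^2bD^\perp)\prec N^{-1}$, and so $N^{-1}\xi^*\Gamma^{3/2}bD^\perp\Gamma^{1/2}\xi\prec N^{-1/2}$. By \eqref{e.exp} and \eqref{e.constraint},
\[
u^*Du-\tr\Gamma D=\pi\cdot\by+\Big(\frac1N\xi^*\Gamma^{1/2}D^\perp\Gamma^{1/2}\xi-\tr\Gamma D^\perp\Big)+O_\prec(N^{-1}).
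\]
The two main terms are independent, and the first is Gaussian with variance $N^{-1}\pi^T\mathbf P^{-1}\pi$. The second has the law of $N^{-1}\sum_k\beta_k(|\xi_k|^2-1)$, where the $\beta_k$ are the eigenvalues of $\Gamma^{1/2}D^\perp\Gamma^{1/2}$. These are bounded, so the central limit theorem gives the claim.
\end{proof}

\appendix
\section{}

This appendix contains two elementary arguments used above.

\begin{proof}[Proof of Lemma \ref{l.rec}]
Fix an integer $k\ge1$. In $\E|\mathcal Z|^{2k}$, replace one factor $\mathcal Z$ by $\dv K$ and integrate by parts. The polynomial bounds make the exceptional events negligible. So, for every $\eps>0$ and large $N$,
\[
\E|\mathcal Z|^{2k}\le N^\eps\Pi\,\E|\mathcal Z|^{2k-1}+N^{2\eps}\Pi^2\,\E|\mathcal Z|^{2k-2}+\Pi^{2k}.
\]
Young's inequality gives $\E|\mathcal Z|^{2k}\le C_k(N^\eps\Pi)^{2k}$, and Markov's inequality completes the proof.
\end{proof}

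\begin{lem}\label{l.simple}
For large $N$, the spectrum of $H$ is almost surely simple.
\end{lem}

\begin{proof}
The number of distinct eigenvalues is maximal outside a proper real analytic subset of the unitary group. At such points the multiplicities are locally constant. Suppose that an eigenspace, with projection $\mathcal P$, has dimension at least two there. By first order perturbation theory and \eqref{e.dG}, $\mathcal P[K,A]\mathcal P$ is a multiple of $\mathcal P$ for every anti-Hermitian $K$.

Take orthonormal vectors $u,u'$ in the eigenspace, and let $y=(1-\mathcal P)Au$ and $K=yu^*-uy^*$. Then $u'^*[K,A]u'=0$ and $u^*[K,A]u=-2\|y\|^2$, so $y=0$. Thus the eigenspace is invariant under $A$, and it contains a common eigenvector of $A$ and $\wt B$. This has probability zero, because all eigenspaces of $A$ and $B$ have dimension $o(N)$ by Assumption~\ref{a.main}.
\end{proof}

\end{document}
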